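\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Hb}{\overline{\mathcal H}}
\newcommand{\corr}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\ad}{ad}
\allowdisplaybreaks

\begin{document}
\title{The degree of the Prym--Tyurin map in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a general principally polarised abelian sixfold is the Prym--Tyurin variety of exactly $5600$ covers of the line with monodromy group $W(E_6)$.
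We deduce this from a formula for triple Hodge integrals on spaces of Weyl group covers.
\end{abstract}
\maketitle

\section{Introduction}
Can a general principally polarised abelian variety be built from a curve?
If so, in how many ways?
In dimension at most $3$, it is the Jacobian of a unique curve.
In dimension $5$, it is the Prym variety of exactly $27$ \'etale double covers, by a theorem of Donagi and Smith \cite{DS}.
In dimension $6$, Prym varieties no longer suffice.
Kanev \cite{K} proposed using covers of $\mathbf P^1$ with monodromy group $W(E_6)$ instead, and Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO} proved that a general abelian sixfold arises from finitely many of them.
As far as we know, the number has not been determined.
We find it as an application of our main theorem (Theorem~\ref{thm:main}), which evaluates a family of Hodge integrals for all simply laced Weyl groups.

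The degrees of several other Prym maps are known.
Nagaraj--Ramanan \cite{NR} and Bardelli--Ciliberto--Verra \cite{BCV} treated double covers of genus $3$ curves with $4$ branch points, and Lange--Ortega \cite{LO} treated non-cyclic triple covers of genus $2$ curves.
Closest to this paper is the work of Len--Molcho--Nabijou \cite{LMN}, who recover these degrees and the number $27$ as ratios of Hodge integrals.
They give a recursive algorithm for Hodge integrals on spaces of covers, implement it for double covers, and work out some triple covers.
Kanev's covers have degree $27$ and $24$ branch points.
To handle them, we replace the recursion by a closed formula.

We state the application in \S\ref{sec:intro6} and the general formula in \S\ref{sec:intromain}.

\subsection{Abelian sixfolds}\label{sec:intro6}
The group $W(E_6)$ permutes the $27$ lines on a cubic surface.
Let $\Hur$ be the moduli space of covers $C\to\mathbf P^1$ of degree $27$ with this monodromy group and with $24$ unordered branch points, each with a reflection as its local monodromy.
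The covers are taken up to automorphisms of $\mathbf P^1$.
Incidence of lines defines an endomorphism $\Sigma$ of the Jacobian of $C$ with $(\Sigma-1)(\Sigma+5)=0$.
The image of $\Sigma-1$ is a principally polarised abelian variety of dimension $6$.
This defines the \emph{Prym--Tyurin map}
\[\PT\colon\Hur\to\A_6\]
between spaces of dimension $21$; see \cite[\S 1]{ADFIO}.

\begin{theorem}\label{thm:degree}
A general principally polarised abelian sixfold is the Prym--Tyurin variety of exactly $5600$ points of $\Hur$.
That is, the map $\PT$ on coarse spaces has degree $5600$.
\end{theorem}

The proof does not assume that $\PT$ is dominant.
Its last step is a finite calculation with rational numbers, which was carried out exactly and by hand.
In \S\ref{sec:applications} and Appendix~\ref{sec:states}, we give its input, its procedure, and its output, but not the individual sums.
Remark~\ref{rem:check} describes a check on the result.

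\subsection{Main theorem}\label{sec:intromain}
Let $W$ be a simply laced Weyl group with reflection representation $V$ of dimension $r$.
A \emph{flat} is a subspace of $V$ spanned by roots.
For $w\in W$, the image $\Mov w$ of $w-1$ is a flat; denote its dimension by $\ell(w)$.
For a flat $M$, let $W_M$ be the Weyl group of the roots in $M$.
An element $w\in W_M$ is \emph{elliptic} if $\Mov w=M$.

Define integer valued class functions $a_m$ and, for even $k>0$, class functions $\phi_k$ by
\[\det(t-w)=\prod_{m\geq1}(t^m-1)^{a_m(w)},\qquad \phi_k=\sum_{m\geq2}(m-m^{1-k})\,a_m.\]
For an irreducible character $\chi$, let $c_\chi$ be the scalar by which the sum of the reflections acts.
Define an operator $L_k$ on class functions by
\begin{equation}\label{eq:L}
L_k\chi=\sum_{m\geq1}\sum_{\chi'}\Big(\frac{c_\chi-c_{\chi'}}{m}\Big)^k\,(ma_m\chi,\chi')\,\Big(\frac{\chi'(1)}{\chi(1)}\chi-\chi'\Big),
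\end{equation}
where $\chi'$ runs over the irreducible characters and $(\ ,\ )$ is the usual inner product.

A \emph{state} is a pair $\sigma=(w,U)$, where $U$ is a flat containing $\Mov w$.
Its \emph{weight} is $|\sigma|=2\dim U-\ell(w)$.
States form a monoid under $(w,U)(w',U')=(ww',U+U')$, and we will see that the weight is subadditive.
Let $S$ be the ring of $W$-invariants in the associated graded ring of the monoid algebra over $\mathbf Q$.
It is commutative, because $\sigma\sigma'=(w\cdot\sigma')\sigma$.
We view its elements as functions on states.
Let $T\in S$ be the sum of $(t,\Mov t)$ over all reflections $t$, and set
\[\langle x\rangle=x(1,V)/|W|\quad\text{for }x\in S.\]

A class function $f$ acts on $S$ by multiplying the state $(w,U)$ by $f(w)$.
The operator $L_k$ also acts on $S$.
Indeed, for fixed flats $M\subset U$, the values of $x\in S$ on the states $(w,U)$ with $\Mov w=M$ form a class function on $W_M$ supported on the elliptic elements.
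We apply to it the operator $L_k$ of $W_M$, which preserves such functions (Lemma~\ref{lem:L}).
All these operators preserve the weight and are self-adjoint for the pairing $\langle xy\rangle$.

Fix $g\geq1$ and set $n=2g+2r$.
For class functions $f,h$ and a weight preserving self-adjoint operator $K$ on $S$, set
\[F(f,h;K)=\frac{n!}{(2g-1)!}\int_0^1s^{2g-1}\big\langle e^{T}\,[f,\,e^{-sT}Ke^{sT}]\,h\,e^{-T}\big\rangle\,ds.\]
Here the product of operators is applied to $1\in S$.
Since $T$ is nilpotent, the integrand is a polynomial.

Let $\Hb$ be the stack of admissible $W$-covers $\widetilde C$ of stable $n$-pointed rational curves whose local monodromies are reflections with roots spanning $V$.
The covers may be disconnected.
The Hodge bundle $\E$, with fibres $\operatorname{Hom}_W(V,H^0(\omega_{\widetilde C}))$, has rank $g$.
For even $k>0$, set
\[p_k=\frac{k!}{B_k}\operatorname{ch}_{k-1}(\E),\]
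where $B_k$ is the Bernoulli number.

\begin{theorem}\label{thm:main}
Let $k$ and $k'$ be positive even integers with $k+k'=2r$.
Then
\[\int_{\Hb}p_{2g}\,p_k\,p_{k'}=F(\phi_k,\phi_{k'};L_{2g}).\]
\end{theorem}

\subsection{Ideas in the proof}
The stack $\Hb$ is smooth and proper.
For $W(E_6)$, it gives a complete parametrisation of $\A_6$, and so, as in \cite{LMN}, the degree is a multiple of any non-zero Hodge integral of top degree.
We choose $p_{12}p_8p_4$ and expand it by Grothendieck--Riemann--Roch, following Mumford \cite{Mum} and Faber \cite{Fab}.

The class $p_{2g}$ is a multiple of $\lambda_g\lambda_{g-1}$.
As on $\M_g$, it vanishes on a boundary divisor unless one side has a Hodge bundle of rank zero.
Goulden--Jackson--Vakil \cite{GJV} use this vanishing to relate $\lambda_g\lambda_{g-1}$-integrals to Hurwitz numbers of genus zero.
For us, the ring $S$ records the sides of rank zero.
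It is an analogue of the graded ring of partial permutations of Ivanov--Kerov \cite{IK}, and the coefficients of $T^i$ are variants of the factorisation numbers of Douvropoulos--Lewis--Morales \cite{DLM}.
What remains on the other side is the operator $L_{2g}$.
For symmetric groups, the integrals that it encodes occur in \cite{BP}.

\subsection{Conventions and organisation}
The ground field is $\mathbf C$, and cycles have rational coefficients.
Integrals over stacks take automorphisms into account.
All $\psi$-classes and boundary classes are pulled back from $\M_{0,N}$.

In \S\ref{sec:hodge}, we collect the properties of the classes $p_k$.
In \S\ref{sec:param}, we write $\deg\PT$ as an integral.
We study the ring $S$ in \S\ref{sec:ring} and prove Theorem~\ref{thm:main} in \S\ref{sec:tails}.
In \S\ref{sec:applications}, we specialise to $E_6$, using the data in Appendix~\ref{sec:states}.

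\section{Hodge classes on spaces of covers}\label{sec:hodge}
Let $\M_{0,N}(BW)$ be the stack of admissible $W$-covers of stable $N$-pointed rational curves \cite{ACV}.
It is a smooth proper Deligne--Mumford stack, flat over $\M_{0,N}$.
A cover of a smooth curve is given by a tuple $(w_1,\dots,w_N)$ with product $1$, and each tuple contributes $1/|W|$ to the degree over $\M_{0,N}$ \cite{JK}.
By the Chevalley--Weil formula, the rank of $\E$ at such a cover is
\begin{equation}\label{eq:rank}
\operatorname{rk}\E=\tfrac12\sum\ell(w_i)-\dim\sum\Mov w_i.
\end{equation}

Let $\delta_I$ be the boundary divisor that separates $I\subset\{1,\dots,N\}$ from its complement $I^c$.
Denote by $w_I$ the monodromy at the node, and by $\psi'$ and $\psi''$ the cotangent classes at the node on the two sides.
On $\delta_I$, the bundle $\E$ has a filtration whose quotients are the Hodge bundles of the two sides and a flat bundle of residues.
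So $p_k$ restricts to the sum $p_k'+p_k''$ of the classes from the two sides.

\begin{proposition}\label{prop:grr}
We have $c(\E)c(\E^\vee)=1$, and for even $k>0$,
\[p_k=\sum_i\phi_k(w_i)\psi_i^{k-1}-\sum_{\{I,I^c\}}\phi_k(w_I)\Big[\sum_{a+b=k-2}(-\psi')^a\psi''^{\,b}\Big]_{\delta_I}.\]
\end{proposition}
\begin{proof}
Let $e^{2\pi i\theta}$, with $0\leq\theta<1$, run over the eigenvalues of $w$, and let $b_k(w)=\sum B_k(\theta)$ be the sum of the values of the Bernoulli polynomial.
The orbifold version of Mumford's formula \cite{Tse} expresses $k!\operatorname{ch}_{k-1}\E$, for $k\geq2$, linearly in terms of $b_k$.
For odd $k$, we have $b_k=0$ since $V$ is self-dual, and this gives the first assertion.
For even $k$, the expression is
\[b_k(1)\kappa_{k-1}-\sum_ib_k(w_i)\psi_i^{k-1}+\sum_{\{I,I^c\}}b_k(w_I)\Big[\sum_{a+b=k-2}(-\psi')^a\psi''^{\,b}\Big]_{\delta_I}.\]
The multiplication formula for Bernoulli polynomials gives $b_k=B_k\cdot(r-\phi_k)$.
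Now subtract $r$ times the expression for the trivial representation, whose Hodge bundle is zero.
(For permutation representations, the result is \cite[Theorem D]{LMN}.)
\end{proof}

Let $c(t)=\sum\lambda_it^i$ be the Chern polynomial of $\E$.
Then $(k-1)!\operatorname{ch}_{k-1}\E$ is the coefficient of $t^{k-2}$ in $c'(t)/c(t)=c'(t)c(-t)$.
Therefore
\begin{equation}\label{eq:lambda}
p_{2j}\equiv\frac{2j}{|B_{2j}|}\lambda_j\lambda_{j-1}\pmod{\lambda_{j+1},\lambda_{j+2},\dots}.
\end{equation}
In particular, $p_{2j}=0$ wherever $\operatorname{rk}\E<j$.

\section{The degree as an integral}\label{sec:param}
\begin{proposition}\label{prop:degree}
For $W=W(E_6)$ and $g=6$, we have
\[\int_{\Hb}p_{12}p_8p_4=48573564399360000\cdot\deg\PT.\]
\end{proposition}
\begin{proof}
Let $\overline\A_6$ be a smooth toroidal compactification of the stack $\A_6$.
Its Hodge bundle satisfies $c(\E)c(\E^\vee)=1$ in cohomology, and Hirzebruch--Mumford proportionality gives \cite{vdG}
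\[\int_{\overline\A_6}\lambda_1\cdots\lambda_6=\prod_{j=1}^6\frac{|B_{2j}|}{4j}.\]
Since $\lambda_i^2$ lies in the ideal generated by $\lambda_{i+1},\dots,\lambda_6$, the product $\lambda_6\cdots\lambda_{j+1}$ annihilates $\lambda_i$ for all $i>j$.
So \eqref{eq:lambda} gives
\[\int_{\overline\A_6}p_{12}p_8p_4=\frac{12\cdot8\cdot4}{|B_{12}B_8B_4|}\prod_{j=1}^6\frac{|B_{2j}|}{4j}=\frac1{8\cdot24\cdot504\cdot264}=\frac1{25546752}.\]

Let $\Hb^\circ\subset\Hb$ be the closure of the locus of smooth covers with monodromy group $W$.
Choose a normal proper scheme $X$, generically finite over $\Hb^\circ$, on which the Prym--Tyurin map extends to a morphism to $\overline\A_6$.
Over $X$, we have the pull-back $G$ of the universal semi-abelian scheme and the Jacobian $J$ of the family of covers of degree $27$.
Homomorphisms of semi-abelian schemes over a normal base extend from a dense open subset \cite[I.2.7]{FC}.
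So the inclusion $G\to J$ and the map $1-\Sigma\colon J\to G$ are defined over $X$, and their composite on $G$ is $6$.
It follows that the Hodge bundle of $G$ is the $(-5)$-eigenbundle of $\Sigma$ in that of $J$.
This eigenbundle is $\E$; see \cite[\S 3]{ADFIO2}.

A general point of $\Hb^\circ$ has no non-trivial automorphisms, because $W$ has trivial centre.
A general point of $\A_6$ has automorphism group $\{\pm1\}$.
The branch points can be ordered in $24!$ ways.
Hence the integral over $\Hb^\circ$ is $2\cdot24!\cdot\deg\PT/25546752$, which is the number in the statement.

On the other components of $\Hb$, the monodromy group is a proper reflection subgroup of rank $6$, so it has type $A_5A_1$ or $3A_2$.
There $\E$ is the direct sum of the Hodge bundles of families of nodal curves of genera $g_i$, with $\sum g_i=6$.
A polynomial in the Chern classes of the $i$th summand vanishes if its degree exceeds $3g_i$.
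Since $21>18$, these components contribute zero.
\end{proof}

\section{The ring of states}\label{sec:ring}
Let $\sigma_i=(w_i,U_i)$ be states with $w_1\cdots w_N=1$.
The dimension of $\sum U_i$ exceeds that of $\sum\Mov w_i$ by at most $\sum(\dim U_i-\ell(w_i))$.
So \eqref{eq:rank} gives
\begin{equation}\label{eq:bound}
0\leq2\operatorname{rk}\E\leq\sum|\sigma_i|-2\dim\sum U_i.
\end{equation}
Now take arbitrary states $\sigma_1,\dots,\sigma_j$ with product $(w,U)$, and append the state $(w^{-1},\Mov w)$.
For the resulting tuple, \eqref{eq:bound} reads
\begin{equation}\label{eq:tail}
0\leq2\operatorname{rk}\E\leq|\sigma_1|+\dots+|\sigma_j|-|\sigma_1\cdots\sigma_j|.
\end{equation}
Thus the weight is subadditive, and $\E=0$ for the products that survive in $S$.

Given $x_i\in S$, write $x_I=\prod_{i\in I}x_i$.

\begin{lemma}\label{lem:order}
The operator $\phi_k$ on $S$ is a differential operator of order at most $k$.
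\end{lemma}
\begin{proof}
Take homogeneous $x_1,\dots,x_{k+1}\in S$ and a $W$-orbit $O$ of states of weight $\sum|x_i|$.
To a tuple $(w_1,\dots,w_{k+2})$, attach the sum of $\prod_{i\leq k+1}x_i(w_i,U_i)$ over all flats $U_i$ for which the product of these $k+1$ states lies in $O$.
This sum is invariant under conjugation and pure braids, so it is a locally constant function on $\M_{0,k+2}(BW)$.
By \eqref{eq:tail}, we have $p_k=0$ on its support.
Integrating Proposition~\ref{prop:grr} against this function, for every $O$, gives
\[\sum_{I\subset\{1,\dots,k+1\}}(-1)^{|I|}\,x_{I^c}\,\phi_k(x_I)=0.\]
The term $I=\emptyset$ may be included since $\phi_k(1)=0$.
The identity says that every $k$-fold commutator of $\phi_k$ with elements of $S$ is $S$-linear.
\end{proof}

We now write $F$ as a finite sum.
For a class function $f$, set
\[\Delta_jf=\sum_i(-1)^{j-i}\binom jiT^{j-i}f(T^i),\qquad y_c(f,N)=\sum_{j\leq c}\binom NjT^{c-j}\Delta_jf.\]
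Then $y_c(f,i)=T^{c-i}f(T^i)$ for $0\leq i\leq c$.
By Lemma~\ref{lem:order}, we have $\Delta_j\phi_k=0$ for $j>k$, so $y_c(\phi_k,N)$ has degree at most $k$ in $N$.
For $c\geq k$ and $N>k$, Lagrange interpolation gives
\begin{equation}\label{eq:lagrange}
y_c(\phi_k,N)=\sum_{j=1}^k(-1)^j\binom Nj\binom{N-j-1}{k-j}T^{c-j}\phi_k(T^j).
\end{equation}
Put $u_\alpha=\binom{2g-1+\alpha}{\alpha}$.
For $0\leq c\leq2r$, put $c'=2r-c$ and
\begin{equation}\label{eq:Ec}
G_c(f,h;K)=\sum_{i=0}^c(-1)^i\binom niu_{c-i}\,\big\langle T^{c-i}f(T^i)\cdot Ky_{c'}(h,n-i)\big\rangle.
\end{equation}

\begin{lemma}\label{lem:finite}
We have $G_c(f,h;K)=G_{c'}(h,f;K)$ and
\[F(f,h;K)=\sum_c\big(G_c(f,h;K)-G_c(fh,1;K)\big).\]
\end{lemma}
\begin{proof}
Expand \eqref{eq:Ec} in terms of $\Delta_jf$ and $\Delta_{j'}h$.
Since $\sum u_\alpha t^\alpha=(1-t)^{-2g}$, the sum over $i$ is a multiple of the coefficient of $t^{c-j}$ in $(1-t)^{n-j-j'-2g}$.
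We get
\[G_c=(-1)^c\sum_{j\leq c,\ j'\leq c'}\frac{n!}{j!\,j'!\,(n-j-j')!}\binom{2r-j-j'}{c-j}\big\langle T^{c-j}\Delta_jf\cdot KT^{c'-j'}\Delta_{j'}h\big\rangle,\]
which has the stated symmetry.
Next, we have
\[e^{-sT}f(e^T)=e^{(1-s)T}\sum_j\frac{\Delta_jf}{j!},\qquad e^{sT}h(e^{-T})=e^{-(1-s)T}\sum_j\frac{(-1)^j\Delta_jh}{j!}.\]
By self-adjointness and the beta integral, the first term of the commutator in $F$ therefore contributes $\sum_cG_c(f,h;K)$.
In the same way, the second contributes $-\sum_cG_c(1,fh;K)$.
\end{proof}

The next lemma will shorten the calculation for $E_6$.

\begin{lemma}\label{lem:vanish}
If $a+b+k\leq2r$, then $F(\phi_a,\phi_b;\phi_k)=0$.
\end{lemma}
\begin{proof}
Let $Z=[\phi_a,\ad_T^j\phi_k]$.
It suffices to show that $\langle e^TZ\phi_be^{-T}\rangle=0$ for every $j\leq 2r$.
The operator $Z$ raises the weight by $j$, and its adjoint is $(-1)^{j+1}Z$.
Taking adjoints, and then changing the sign of $T$ in both exponentials, gives $\langle e^TZ\phi_be^{-T}\rangle=-\langle e^T\phi_bZe^{-T}\rangle$.
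So this number is a multiple of $\langle\ad_T^{2r-j}[Z,\phi_b]\rangle$.
By Lemma~\ref{lem:order}, the order of $[Z,\phi_b]$ is at most $a+b+k-j-2$, which is less than $2r-j$.
\end{proof}

\section{Rational tails}\label{sec:tails}
\subsection{Restriction to the boundary}
Let $x_1,\dots,x_N\in S$ be homogeneous of total weight $n$.
The expression
\[\omega(w_1,\dots,w_N)=\sum_{U_1+\dots+U_N=V}\ \prod_ix_i(w_i,U_i)\]
defines a locally constant function on $\M_{0,N}(BW)$.
For a monomial $\gamma$ in the classes $p_k$, let $\Omega^\gamma(x_1,\dots,x_N)$ be the push-forward of $\omega\,p_{2g}\gamma$ to $\M_{0,N}$.

\begin{lemma}\label{lem:split}
Let $f$ be a class function.
Restrict $\omega\,p_{2g}\gamma$ to $\delta_I$, multiply by $f(w_I)$, and push forward to $\M_{0,|I|+1}\times\M_{0,|I^c|+1}$.
The result is
\[1\otimes\Omega^\gamma\big(f(x_I),(x_j)_{j\in I^c}\big)+\Omega^\gamma\big((x_i)_{i\in I},f(x_{I^c})\big)\otimes1.\]
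\end{lemma}
\begin{proof}
Write $p_{2g}=p_{2g}'+p_{2g}''$, and consider the term $p_{2g}''$ from the side $I^c$.
A term of $\omega$ is indexed by states $\sigma_i$.
The side $I^c$ carries the states $\sigma_j$ for $j\in I^c$ and the state $\sigma_I=\prod_{i\in I}\sigma_i$ at the node.
If $|\sigma_I|<\sum_{i\in I}|\sigma_i|$, then \eqref{eq:bound} shows that the Hodge bundle of this side has rank less than $g$, so $p_{2g}''=0$.
Otherwise, \eqref{eq:tail} shows that the Hodge bundle of the side $I$ is zero, so $\gamma$ is also pulled back from the side $I^c$.
The side $I$ then contributes only its degree, as in \cite{JK}.
For a given $\sigma_I$, this degree is the weighted number of factorisations $\sigma_I=\prod\sigma_i$, which is $x_I(\sigma_I)$.
We obtain the first summand.
The term $p_{2g}'$ gives the second.
\end{proof}

In each summand, we call the side that carries the class $1$ the \emph{tail}.
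Write
\[\corr{x\psi^a,y\psi^b}^\gamma=\int\Omega^\gamma(x,y,T,\dots,T)\,\psi_1^a\psi_2^b,\]
with as many copies of $T$ as are needed to make the total weight $n$.
Define $\corr{x\psi^a}^\gamma$ similarly.
We drop $\gamma$ when it is $1$.

\subsection{Integrals with two special points}
\begin{lemma}\label{lem:L}
The operator $L_{2g}$ on class functions is self-adjoint.
If $\Mov w=M$, then $(L_{2g}f)(w)$ depends only on the restriction of $f$ to the elliptic elements of $W_M$, and it can be computed in $W_M$.
Moreover, if $|x|+|y|=2r$, then $\corr{x,y}=\langle x\cdot L_{2g}y\rangle$.
\end{lemma}
\begin{proof}
Put $k=2g$.
For class functions $f$ and $h$, integrate $f(w_1)h(w_2)p_k$ over the part of $\M_{0,k+2}(BW)$ where the last $k$ monodromies are reflections.
Identify class functions with central elements of the group algebra, and let $\tau$ be the sum of the reflections.
By Proposition~\ref{prop:grr}, the integral is the inner product of $h$ with
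\[\sum_j(-1)^j\binom kj\big(\tau^{k-j}*\phi_k(\tau^j*f)-f*\tau^{k-j}*\phi_k(\tau^j)\big).\]
Substitute $f=\chi$ and $\phi_k=r-\sum_{m\geq1}m^{1-k}a_m$.
The result is \eqref{eq:L}, so the integral is $(L_kf,h)$.
In particular, $L_k$ is self-adjoint.

The integrand vanishes unless $\operatorname{rk}\E\geq g$.
Let $M=\sum\Mov w_i$.
By \eqref{eq:rank}, the condition on the rank says that $\ell(w_1)+\ell(w_2)\geq2\dim M$.
It holds exactly when $w_1$ and $w_2$ are both elliptic in $W_M$.
So the integral is the sum over the flats $M$ of $|W_M|/|W|$ times the corresponding integral for the elliptic elements of $W_M$.
This proves the second assertion.
Applying the same decomposition to $\omega$ gives
\[\corr{x,y}=\frac1{|W|}\sum_w\sum_{U+U'=V}x(w,U)\,(L_ky)(w^{-1},U')=\langle x\cdot L_ky\rangle.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:two}
Suppose $|x|+|y|+a+b=2r$.
Then
\[\corr{x\psi^a,y\psi^b}=\sum_{\alpha+\beta=a+b}\kappa_{\alpha\beta}\,\langle T^\alpha x\cdot L_{2g}T^\beta y\rangle,\qquad
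\kappa_{\alpha\beta}=\begin{cases}u_\alpha\binom{2g+a+b-1}{b}&\text{if }\alpha\leq a,\\[2pt] u_\beta\binom{2g+a+b-1}{a}&\text{if }\beta\leq b.\end{cases}\]
The two expressions agree when $(\alpha,\beta)=(a,b)$.
\end{lemma}
\begin{proof}
There are $m=2g+a+b$ copies of $T$.
The class $\psi_1$ is the sum of the divisors $\delta_I$ with $1\in I$ and $2,3\notin I$.
Suppose $a\geq1$, and apply this relation to one factor $\psi_1$.
For reasons of dimension, the side $I$ contributes as a tail only if it has $a$ copies of $T$, and the side $I^c$ only if it has $b+1$ copies.
So Lemma~\ref{lem:split} gives
\[\corr{x\psi^a,y\psi^b}=\binom{m-1}a\corr{T^ax,y\psi^b}+\binom{m-1}b\corr{x\psi^{a-1},T^{b+1}y}.\]
The case $b=0$ follows by induction on $a$ from Lemma~\ref{lem:L}, and the case $a=0$ follows by symmetry.
Substituting these two cases in the recursion gives the general case.
\end{proof}

\subsection{Proof of the main theorem}
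Put $f=\phi_k$, $h=\phi_{k'}$, and $L=L_{2g}$.
If all $x_i=T$, then $\omega$ is the indicator function of $\Hb$.
Expand $p_{k'}$ using Proposition~\ref{prop:grr} and Lemma~\ref{lem:split}.
A tail with $j\geq2$ marked points has dimension $j-2$, so it absorbs the factor $(-\psi')^{j-2}$.
Hence
\begin{equation}\label{eq:first}
\int_{\Hb}p_{2g}p_kp_{k'}=\sum_{j=1}^{k'}(-1)^{j-1}\binom nj\corr{h(T^j)\psi^{k'-j}}^{p_k},
\end{equation}
where the term $j=1$ comes from the classes $\psi_i^{k'-1}$.
We now expand $p_k$ in the same way.
There are two kinds of terms.

In terms of the first kind, the $\psi$-class or the tail involves the special point.
The $\psi$-class replaces $h(T^j)\psi^{k'-j}$ by $fh(T^j)\psi^{2r-1-j}$.
A tail containing the special point and $i-j$ copies of $T$ contributes only if $i>k'$.
It replaces $h(T^j)\psi^{k'-j}$ by
\[(-1)^i\binom{n-j}{i-j}\binom{i-j-1}{k'-j}\,f\big(T^{i-j}h(T^j)\big)\,\psi^{2r-1-i}.\]
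For each $i>k'$, we sum over $j$ using \eqref{eq:lagrange} with $c=N=i$.
Altogether, the terms of the first kind add up to
\[\sum_{i=1}^{2r-1}(-1)^{i-1}\binom ni\corr{fh(T^i)\psi^{2r-1-i}}.\]
By Lemma~\ref{lem:two} with $y=T$ and $b=0$, this is $-\sum_cG_c(fh,1;L)$.
Here we use that $f$ and $L$ annihilate $1\in S$.

In terms of the second kind, only copies of $T$ are involved.
They add up to
\[\sum_{i=1}^k\sum_{j=1}^{k'}(-1)^{i+j}\frac{n!}{i!\,j!\,(n-i-j)!}\corr{f(T^i)\psi^{k-i},\,h(T^j)\psi^{k'-j}}.\]
Apply Lemma~\ref{lem:two}, and group the terms by $c=i+\alpha$.
If $c\leq k$, then $c'\geq k'$ and $\kappa_{\alpha\beta}=u_{c-i}\binom{n-i-j-1}{k'-j}$.
Summing over $j$ using \eqref{eq:lagrange} with $N=n-i$, we get $G_c(f,h;L)$.
If $c>k$, then the same argument with the two points interchanged gives $G_{c'}(h,f;L)$, which equals $G_c(f,h;L)$.
Theorem~\ref{thm:main} now follows from Lemma~\ref{lem:finite}.\qed

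\begin{example}
Take $W=S_3$ and $k=k'=2$, and put $q=1-s$.
The integrand of $F$ is
\[s^{2g}\Big(\frac{3^{2g}-1}8\,(81q^2-34q+2)-\frac{4(2^{2g}-1)}3\,(9q^2-2q)\Big).\]
Its integral vanishes for $g=1,2,3$.
This is as it should be, since $\dim\Hb>\dim\A_g$ in these cases.
\end{example}

\section{Application to abelian sixfolds}\label{sec:applications}
Let $W=W(E_6)$ and $g=6$.
We use Carter's names \cite{Car} for the conjugacy classes.
Let $J_k$ be Jordan's totient function, so that $x^k=\sum_{d\mid x}J_k(d)$.
Below, the indices $d$ and $m$ run over $\{2,3,4,5,6,8,9,12\}$.

\subsection{The operator \texorpdfstring{$L_k$}{L}}
We define operators $R_d$ on the functions on the elliptic classes of each $W_M$, and hence on $S$.
If $W_M$ is a product of symmetric groups, then it has one elliptic class $w$, and $R_d$ is multiplication by $\sum_{d\mid m}ma_m(w)$.
In the other three cases, we give the quadratic form $(f,R_df)$ in Table~\ref{tab:R}.
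The coordinate $\xi_i$ is the value of $f$ on the $i$th class divided by the order $z_i$ of its centraliser in $W_M$.

\begin{table}[ht]
\small
\begin{tabular}{cl}
\toprule
\multicolumn{2}{l}{Type $D_4$: classes $D_4,\ D_4(a_1),\ 4A_1$, with $z=36,96,1152$}\\
$d=2$&$192(\xi_1+4\xi_3)^2+768\xi_2^2$\\
$d=3$&$108\xi_1^2$\\
$d=4$&$48(\xi_1+2\xi_2-8\xi_3)^2$\\
$d=6$&$96(\xi_1+\xi_2+4\xi_3)^2$\\
\midrule
\multicolumn{2}{l}{Type $D_5$: classes $D_5,\ D_5(a_1),\ A_32A_1$, with $z=8,12,96$}\\
$d=2$&$64\xi_1^2+64(\xi_2-2\xi_3)^2+16(\xi_2+4\xi_3)^2$\\
$d=3$&$36\xi_2^2$\\
$d=4$&$48\xi_1^2+32(\xi_2-2\xi_3)^2$\\
$d=6$&$8(\xi_1+2\xi_2-4\xi_3)^2$\\
$d=8$&$16(\xi_1+\xi_2+4\xi_3)^2$\\
\midrule
\multicolumn{2}{l}{Type $E_6$: classes $3A_2,\ A_5A_1,\ E_6,\ E_6(a_1),\ E_6(a_2)$, with $z=648,36,12,9,72$}\\
$d=2$&$96\xi_3^2+96(\xi_2-2\xi_5)^2$\\
$d=3$&$5832\xi_1^2+216\xi_2^2+108\xi_3^2+81\xi_4^2+648\xi_5^2-27(9\xi_1-\xi_3-3\xi_5)^2$\\
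$d=4$&$24(2\xi_2+\xi_3+2\xi_5)^2$\\
$d=6$&$48(\xi_2+\xi_3-2\xi_5)^2+18(9\xi_1-2\xi_2+\xi_3+\xi_4+\xi_5)^2$\\
$d=9$&$9(9\xi_1-\xi_3-2\xi_4-3\xi_5)^2$\\
$d=12$&$9(9\xi_1+4\xi_2+\xi_3+\xi_4+\xi_5)^2$\\
\bottomrule
\end{tabular}
\medskip
\caption{The forms $(f,R_df)$. Those not listed are zero.}\label{tab:R}
\end{table}

\begin{proposition}\label{prop:R}
On the ideal $TS$, we have $L_k=\sum_dJ_k(d)R_d$.
\end{proposition}
\begin{proof}
We use the character table of $W$ \cite{Atlas} and name the characters by their degrees.
The characters $1,6,20,15_p,15_q,30,64,60,24,81$ have $c_\chi=36,24,18,12,12,12,9,6,6,4$, where $15_p=\Lambda^2V$.
A prime denotes the twist by the sign, which negates $c_\chi$.
The characters $10_s,20_s,60_s,80_s,90_s$ have $c_\chi=0$.

Let $\theta_x(\chi)$ be the sum of $(ja_j\chi,\chi')\chi'$ over all $j\geq 1$ and all $\chi'$ with $|c_\chi-c_{\chi'}|=jx$.
The non-zero $\theta_x(\chi)$ for four characters $\chi$ are as follows.
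{\small
\begin{align*}
\theta_{12}(1)&=6-15_p+20_s-15_p'+6'-1',\qquad\theta_9(1)=20-64+90_s-64'+20'-1',\\
\theta_8(1)&=30-81+81'-30'+1',\qquad\theta_5(1)=24-81'+64'-6',\\
\theta_6(1)&=-6+20+15_p+15_q-30-24-20_s-60_s+80_s+15_p'+15_q'-20'+1',\\
\theta_4(1)&=-6+15_p+15_q-30+81+10_s-20_s-80_s-15_q'+30',\\
\theta_3(1)&=6-20-15_p-15_q+64-10_s+20_s+60_s-90_s,\\
\theta_2(1)&=6-20-15_q+30,\qquad\theta_1(1)=-6;\\[4pt]
\theta_{12}(6)&=1+15_p-20_s+15_p'-6'+1',\qquad\theta_5(6)=64-81+24'-1',\\
\theta_6(6)&=-1+20-15_p+30-60-24+20_s+60_s-24'-15_p'-15_q'+30',\\
\theta_4(6)&=-1-15_p+15_q+81-10_s+20_s-90_s+6',\\
\theta_3(6)&=1+15_p-15_q-64+60+24+15_q'-30',\\
\theta_2(6)&=1-15_q+10_s-20_s-60_s+90_s,\qquad\theta_1(6)=-1-20+15_q-30;\\[4pt]
\theta_6(15_q)&=1+60+60_s-80_s+24'-60'+30'-6'+1',\\
\theta_4(15_q)&=1+6+10_s+80_s-81'+15_p'-1',\\
\theta_3(15_q)&=-1-6+20-10_s+60'-24'-15_p'-15_q'+6',\\
\theta_2(15_q)&=-1-6-60+81-10_s+20_s-90_s+81'+15_q'-30',\\
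\theta_1(15_q)&=6-20-81+10_s-20_s-60_s+90_s;\\[4pt]
\theta_9(64)&=-1+20+90_s-64'+20'-1',\qquad\theta_5(64)=6+81-24'+1',\\
\theta_3(64)&=1-6+15_p+30+60+24-10_s+20_s+80_s-90_s+24'-20',\\
\theta_2(64)&=64',\qquad\theta_1(64)=-20-15_p-30-60-24-81+10_s-20_s-80_s.
\end{align*}}%
Put $Q_x\chi=(\deg\theta_x(\chi)/\deg\chi)\,\chi-\theta_x(\chi)$.
Then \eqref{eq:L} says that $L_k\chi=\sum_xx^kQ_x\chi$.
Evaluating on the conjugacy classes gives $\sum_xQ_x\chi=0$ and $\sum_{d\mid x}Q_x\chi=R_d\chi$.

By Lemma~\ref{lem:L}, the formula therefore holds on the restrictions of these four characters to the elliptic classes of every $W_M$.
For $M\neq V$, the restrictions span all functions on the elliptic classes.
For $M=V$, they span the hyperplane $9\xi_1-\xi_3+\xi_4-3\xi_5=0$.
The first five rules in \S\ref{sec:rulesE} show that the elliptic part of any element of $TS$ lies in this hyperplane.
\end{proof}

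\subsection{Evaluation}
By Lemma~\ref{lem:finite}, the number $F(f,\phi_4;K)$ is equal to
\begin{multline}\label{eq:E6}
\sum_{0\leq i\leq c\leq12}(-1)^i\binom{24}i\binom{11+c-i}{11}\\
\times\big\langle T^{c-i}f(T^i)\cdot Ky_{12-c}(\phi_4,24-i)-T^{c-i}f\phi_4(T^i)\cdot KT^{12-c}\big\rangle.
\end{multline}
The operators $L_{12}$ and $\sum J_{12}(d)R_d$ can differ only on the states $(w,V)$ with $w$ elliptic in $W$, which have weight $6$.
In weight $6$, the arguments of $K$ in \eqref{eq:E6} lie in $TS$.
Therefore
\begin{equation}\label{eq:sum}
F(\phi_8,\phi_4;L_{12})=\sum_m\sum_d(m-m^{-7})J_{12}(d)\,F(a_m,\phi_4;R_d).
\end{equation}

Call $w$ \emph{large} if the root system in $\Mov w$ has a component of rank at least $3$.
Appendix~\ref{sec:states} gives the pairing on the states with large $w$, and the action of $T$ on all states that lead to them.
These data suffice to evaluate \eqref{eq:sum}, in three steps.
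\begin{enumerate}
\item For $m\geq4$, the function $a_m$ is supported on large elements.
In \eqref{eq:E6}, move the factor $T^{c-i}$ to the other side of the product, and evaluate the pairing on the support of $a_m(T^i)$.
\item For $f=\phi_2$ and $f=\phi_4$, Lemma~\ref{lem:vanish} allows us to replace $R_2$ and $R_3$ by
\[R_2+\tfrac{32}3\phi_2-\tfrac{48}5\phi_4\quad\text{and}\quad R_3-\tfrac{81}8\phi_2+\tfrac{81}{10}\phi_4.\]
These two operators and the remaining $R_d$ are supported on large elements.
Evaluate the pairing in \eqref{eq:E6} on their support.
\item Write $a_2$ and $a_3$ as linear combinations of $\phi_2$, $\phi_4$, and the $a_m$ with $m\geq4$.
\end{enumerate}
The results are in Table~\ref{tab:F}.

\begin{table}[ht]
\footnotesize
\begin{tabular}{rrrrr}
\toprule
$m$&$d=2$&$d=3$&$d=4$&$d=5$\\
\midrule
2&$220985329464582144$&$354881503898158608$&$27198402744016896$&$451224267064200$\\
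3&$4787883082217067168$&$-6343516741772972916$&$303584256807718656$&$-19152780584779800$\\
4&$-164075435225210880$&$124226486934914448$&$-13373947060518912$&$334734828106000$\\
5&$309035193913242272$&$-201570471752984964$&$26299672702795520$&$-405310139062500$\\
6&$-105894513345159168$&$70021052829940464$&$-9444877444423680$&$67130013119400$\\
8&$-157934312495382528$&$89024827122540288$&$-13036569105530880$&$130317009110400$\\
9&$67472714667002400$&$-42488239441062240$&$5808760990099200$&$-34141025639700$\\
12&$28685194195230720$&$-13880298196996560$&$2238690211430400$&$-18881167737600$\\
\midrule
$m$&$d=6$&$d=8$&$d=9$&$d=12$\\
\midrule
2&$11981388039699456$&$154542513979392$&$415760634389016$&$-9056788070400$\\
3&$-149996694538249776$&$-3225192529671168$&$-6750102192232392$&$130469138118144$\\
4&$2016140744894976$&$51201062993920$&$107969280205248$&$-2040651325440$\\
5&$-2355206495403888$&$-52707469739008$&$-142612434240948$&$2805820674048$\\
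6&$582616273720320$&$-828109750272$&$38948734414296$&$-951934685184$\\
8&$689079596212224$&$20463715614720$&$47526529389696$&$-880443260928$\\
9&$-333240456613680$&$-3139524541440$&$-20771924183640$&$500205041280$\\
12&$-51083835425280$&$-2885265653760$&$-5738512515120$&$75455815680$\\
\bottomrule
\end{tabular}
\medskip
\caption{The numbers $F(a_m,\phi_4;R_d)$. For $m\geq4$, they have been divided by $253$.}\label{tab:F}
\end{table}

\begin{example}
We compute the entry with $m=12$ and $d=5$, in the notation of Appendix~\ref{sec:states}.
The function $a_{12}$ is the indicator function of the Coxeter class, so only $i=6$ contributes to \eqref{eq:E6}.
On this class, $T^6=41472$ and $\phi_4=1975/288$, and the centraliser has order $12$.
The relevant states in the support of $R_5$ are $[5]t$, which occurs $12$ times in $\partial\{E_6\}$, and $[5]$, which occurs $144$ times in $\partial^2\{E_6\}$.
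On these two states, the powers of $T$ take the values $625$ and $125$, and $y(\phi_4,18)$ takes the values $7940$ and $1255/2$.
So $F(a_{12},\phi_4;R_5)$ is
\[\binom{24}6\frac{41472}{12}\cdot5\Big(12\cdot12\big(7940-625\cdot\tfrac{1975}{288}\big)+78\cdot144\big(\tfrac{1255}2-125\cdot\tfrac{1975}{288}\big)\Big),\]
which is $-253\cdot18881167737600$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Multiply the entries in row $m$ of Table~\ref{tab:F} by $J_{12}(d)$, add them, and write the sum as $m^7N_m$.
We get
\begin{align*}
N_2&=579213354596733778521600,&N_3&=-591851698697252607213600,\\
N_4&=1228729134778644844800,&N_5&=-304350744755142540000,\\
N_6&=12933549215621798400,&N_8&=3976830138405196800,\\
N_9&=-477094419508543200,&N_{12}&=-34378163599852800.
\end{align*}
By Theorem~\ref{thm:main} and \eqref{eq:sum},
\begin{align*}
\int_{\Hb}p_{12}p_8p_4&=255N_2+6560N_3+253\sum_{m\geq4}(m^8-1)N_m\\
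&=272011960636416000000\\
&=5600\cdot48573564399360000.
\end{align*}
Proposition~\ref{prop:degree} now gives $\deg\PT=5600$.
\end{proof}

\begin{remark}\label{rem:check}
By Proposition~\ref{prop:degree}, the sum \eqref{eq:sum} must be a non-negative integer multiple of
\[48573564399360000=2^{11}\cdot3^6\cdot5^4\cdot7^2\cdot11\cdot13\cdot17\cdot19\cdot23.\]
No entry of Table~\ref{tab:F} is derived from this fact, so it is an independent test of the arithmetic.
\end{remark}

\appendix
\section{States of type \texorpdfstring{$E_6$}{E6}}\label{sec:states}
For a state $\sigma$, let $\partial\sigma$ be the formal sum of the states $\sigma'$, taken over all ways of writing $\sigma=\sigma'\cdot(\rho,\Mov\rho)$ with $\rho$ a reflection and $|\sigma'|=|\sigma|-1$.
Then $(Tx)(\sigma)=x(\partial\sigma)$.
For $\sigma=(w,U)$, a reflection $\rho\in W_U$ contributes as follows.
If $\ell(w\rho)>\ell(w)$, it contributes $(w\rho,U)$.
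Otherwise, it contributes $(w\rho,U')$ for every flat $U'$ of codimension one in $U$ that contains $\Mov w\rho$ but not $\Mov\rho$.

We label $(w,U)$ by a monomial with one factor for each irreducible component of $W_U$.
The factor records the conjugacy class of the corresponding component of $w$.
On these monomials, $\partial$ acts as a derivation.

\subsection{Type \texorpdfstring{$A$}{A}}
Write $[\mu]$ for the cycle type $\mu$, and abbreviate $t=[2]$, $e=[11]$, and $1=[1]$.
Then $\partial$ either merges two parts $a$ and $b$, with multiplicity $ab$, or splits a part into $a$ and $b$, with multiplicity $a+b$ (halved if $a=b$).
After a split, $a$ and $b$ lie in different factors, and the other parts are distributed between these two factors in all ways.
For example, $\partial[31]=3[4]+3[21]+3te$.

\subsection{Type \texorpdfstring{$D$}{D}}
Write $(\lambda;\mu)$ for the class with positive cycles $\lambda$ and negative cycles $\mu$.
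Classes of $W(D_4)$ are taken up to triality.
{\small
\begin{align*}
\partial(;31)&=9[4]+3t^3,\qquad\partial(;22)=12[4],\qquad\partial(;1111)=12t^3,\\
\partial(1;21)&=4(;31)+2(;22)+8[31]+2[22]+4t^2e,\\
\partial(2;11)&=8(;31)+(;1111)+6[22]+3t^2e,\\
\partial(31;)&=9(1;21)+9[211]+9te^2,\\
\partial(11;11)&=8(1;21)+2(2;11)+8[211]+2te^2,\\
\partial(211;)&=8(31;)+3(11;11)+6[1111]+9e^3,\\
\partial(;41)&=4(;31)+8[5]+4[4]t+4[3]t^2,\\
\partial(;32)&=2(;31)+3(;22)+12[5]+3[4]t,\\
\partial(;2111)&=2(;1111)+6[4]t+12[3]t^2,\\
\partial(5;)&=5\big((;41)+(;32)+(1;21)+[41]+[32]+[31]t+[3]te\big),\\
\partial(1;31)&=6(;41)+2(;32)+3(1;21)+12[41]+6[4]e+3[22]t+6[21]t^2,\\
\partial(1;22)&=8(;32)+4(1;21)+16[41]+8[4]e,\\
\partial(1;1111)&=8(;2111)+12[22]t+24[21]t^2,\\
\partial(2;21)&=8(;41)+4(;32)+(;2111)+2(1;21)+2(2;11)+8[32]+[4]e+4[3]te+4[21]t^2,\\
\partial(3;11)&=12(;41)+3(;2111)+3(2;11)+4[32]+2[31]t+3[22]t+3[21]t^2,\\
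\partial(41;)&=8(5;)+4(1;31)+2(1;22)+4(31;)+8[311]+4[221]\\*&\quad+8[31]e+4[211]t+4[3]e^2+8[21]te,\\
\partial(32;)&=12(5;)+3(2;21)+(3;11)+2(31;)+3(11;11)+2[311]+6[221]\\*&\quad+[31]e+3[211]t+9[21]te,\\
\partial(11;21)&=2(2;21)+8(1;31)+4(1;22)+2(11;11)+16[311]+8[22]e+4[3]e^2+8[111]t^2,\\
\partial(21;11)&=(1;1111)+4(3;11)+8(1;31)+4(2;21)+2(11;11)+8[221]\\*&\quad+5[22]e+2[211]t+4[21]te+2[111]t^2,\\
\partial(311;)&=3(11;21)+12(41;)+2(32;)+3(211;)+12[2111]\\*&\quad+12[211]e+3[1111]t+15[21]e^2+12[111]te,\\
\partial(221;)&=2(21;11)+8(41;)+8(32;)+4(211;)+8[2111]+10[211]e+8[21]e^2+4[111]te.
\end{align*}}%

\subsection{Type \texorpdfstring{$E$}{E}}\label{sec:rulesE}
Write $\{w\}$ for $(w,V)$.
{\small
\begin{align*}
\partial\{3A_2\}&=36[3]^2t,\\
\partial\{A_5A_1\}&=6(;2111)+3[6]+18[5]t+9[3]^2t,\\
\partial\{E_6\}&=12(;41)+6[6]+12[5]t+6[3]^2t,\\
\partial\{E_6(a_1)\}&=9(;41)+9(;32)+9[6]+9[5]t,\\
\partial\{E_6(a_2)\}&=24(;32)+12[6],\\
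\partial\{D_5\}&=4[42]+8\big(\{E_6\}+\{E_6(a_1)\}+(5;)+(1;31)+[51]+[5]e+[41]t+[32]t+[3][21]t\big),\\
\partial\{D_5(a_1)\}&=12\big(\{E_6(a_1)\}+(5;)+[51]+[5]e\big)+4\{E_6(a_2)\}+4(1;31)+6(1;22)+3[42]+6[41]t,\\
\partial\{A_32A_1\}&=16\{A_5A_1\}+4(1;1111)+6[42]+12[41]t+24[32]t+24[3][21]t,\\
\partial\{A_5\}&=6\{E_6\}+12\{E_6(a_1)\}+2\{E_6(a_2)\}+\{A_5A_1\}+12(5;)+6(2;21)\\*&\quad+6[33]+6[5]e+12[41]t+9[3]^2e,\\
\partial\{A_4A_1\}&=10\{E_6\}+10\{E_6(a_1)\}+5\{A_5A_1\}+2(5;)+[51]+10[3][21]t\\*&\quad+5\big((2;21)+(3;11)+[42]+[41]t+[32]t\big),\\
\partial\{A_4\}&=\{A_4A_1\}+5\big(\{A_5\}+(11;21)+(32;)+[411]+[3][111]t\big)\\*&\quad+10\big(\{D_5\}+\{D_5(a_1)\}+(41;)+[321]+[32]e\big)+15\big([41]e+[311]t+[3][21]e\big),\\
\partial\{D_4\}&=6\{D_5(a_1)\}+3[222]+18\big(\{D_5\}+(41;)+[411]+2[41]e+[221]t+[21]^2t\big),\\
\partial\{D_4(a_1)\}&=24\big(\{D_5(a_1)\}+(41;)+[411]+2[41]e\big),\\
\partial\{4A_1\}&=24\{A_32A_1\}+12[222]+72[221]t+72[21]^2t,\\
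\partial\{A_3A_1\}&=\{A_32A_1\}+[411]+2[41]e+4\big(\{D_5(a_1)\}+(41;)+(21;11)+[311]t+[3][111]t\big)\\*&\quad+8\big(\{A_4A_1\}+\{A_5\}+\{D_5\}+(32;)+[321]+[221]t\big)+12\big([32]e+[3][21]e+[21]^2t\big),\\
\partial\{A_3\}&=2\{A_3A_1\}+16\{A_4\}+8\{D_4\}+4\{D_4(a_1)\}+4(221;)+8[2211]+56[311]e\\*&\quad+16\big((311;)+[3111]+[221]e+[2111]t+[21][111]t\big)+24\big([3][111]e+[21]^2e\big).
\end{align*}}%

\subsection{The elements \texorpdfstring{$y_c$}{y}}
On a state $(w,U)$ of weight $c$, write $A$ for the value of $T^c$ and
\[y_c(\phi_4,N)=\tfrac{15}8\,NA-\tfrac5{36}\binom N2P+\tfrac5{12}\binom N3Q+\binom N4R.\]
The functions $A$, $P$, $Q$, and $R$ start in weights $0$, $2$, $3$, and $4$, respectively.
In its starting weight, each of $P$, $Q$, and $R$ is determined by the identity $y_c(\phi_4,c)=\phi_4(w)A$.
In higher weights, they are obtained by applying $\partial$, and the identity serves as a check on the rules.
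Table~\ref{tab:y} lists the values on the states $\{w\}$.

\begin{table}[ht]
\small
\begin{tabular}{lrrrrr}
\toprule
$w$&$c$&$A$&$P$&$Q$&$R$\\
\midrule
$3A_2$&6&9720&11016&0&0\\
$A_5A_1$&6&23328&44064&1620&$-36$\\
$E_6$&6&41472&117504&6480&576\\
$E_6(a_1)$&6&59049&185895&10935&$-783$\\
$E_6(a_2)$&6&77760&264384&16200&$-3240$\\
$D_5$&7&1835008&6455296&438272&$-24064$\\
$D_5(a_1)$&7&2322432&8561664&592128&$-62976$\\
$A_32A_1$&7&860160&2242560&130560&0\\
$A_5$&7&2204496&7674912&522936&$-27378$\\
$A_4A_1$&7&1859375&5946875&383500&3325\\
$A_4$&8&77437500&293512500&21258750&$-1851350$\\
$D_4$&8&69672960&265420800&19215360&$-1704960$\\
$D_4(a_1)$&8&82575360&322928640&23592960&$-2641920$\\
$4A_1$&8&30965760&92897280&6082560&$-184320$\\
$A_3A_1$&8&75694080&274452480&19507200&$-1139200$\\
$A_3$&9&2740469760&10717056000&795813120&$-76147200$\\
\bottomrule
\end{tabular}
\medskip
\caption{The values of $A,P,Q,R$ on $\{w\}$ for the sixteen large classes.}\label{tab:y}
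\end{table}

\subsection{The pairing}
If $|x|+|y|=12$, then
\[\langle xy\rangle=\sum_w\frac1{z_w}\sum_{U,U'}x(w,U)\,y(w,U').\]
Here $w$ runs over representatives of the conjugacy classes, and $z_w$ is the order of the centraliser in $W$.
The inner sum is over the \emph{complementary} pairs, namely those with $U+U'=V$ and $U\cap U'=\Mov w$.
In the order of Table~\ref{tab:y}, the numbers $z_w$ are
\[648,\ 36,\ 12,\ 9,\ 72,\ 8,\ 12,\ 96,\ 12,\ 10,\ 10,\ 36,\ 96,\ 1152,\ 16,\ 32.\]

The flats $\Mov w$ and $V$ are always complementary.
If $\ell(w)=4$, then so are any two distinct flats of dimension $5$ containing $\Mov w$.
These flats have the labels
\begin{itemize}
\item $(2;21)$, $[42]$, $[41]t$, $[41]t$ for the class $A_3A_1$;
\item $(5;)$, $(5;)$, $[51]$, $[5]e$ for the class $A_4$;
\item $(1;\mu)$, three times, for each elliptic class $(;\mu)$ of $W(D_4)$.
\end{itemize}
For the class $A_3$, the numbers of complementary pairs with $\dim U=4$ and $\dim U'=5$ are
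\[\begin{array}{c|cccc}
&(41;)&(11;21)&[411]&[41]e\\\hline
{[4]e}&8&0&2&4\\
{[41]}&8&4&4&12\\
(1;21)&4&0&4&8
\end{array}\]

\end{document}
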